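\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem*{theo*}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\Corr}{\mathrm{Corr}}
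\newcommand{\Refresh}{\mathrm{Refresh}}

\title{Quantum repeater chains:\\ capacity at every distance with bounded memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A chain of quantum repeaters transmits at the capacity of a single link if every station can decode and re-encode long blocks. In this strategy the memory of a station grows with the length of the chain. We show that no such growth is needed. For every finite-dimensional channel and every rate below its quantum capacity, stations with a fixed number of qubits sustain that rate over any number of links, with arbitrarily small error in diamond norm. No classical side channel is used. If neighbours may exchange classical messages, the same holds for the two-way assisted capacity, including that of the pure-loss channel. For weakly noisy qubit links, one memory qubit per station is enough, even when the stations are noisy, and the rate tends to one as the noise vanishes.

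These results follow from the construction of a fault-tolerant quantum memory on a line whose rate is arbitrarily close to one. It uses nearest-neighbour gates only, needs no noiseless classical processing, and tolerates coherent noise.
\end{abstract}

\tableofcontents

\section{Introduction}

In a repeater chain, a sender and a receiver are joined by $L$ noisy links placed end to end. Between two consecutive links sits a \emph{station}, which processes what it receives before passing it on. The basic resource of a station is its quantum memory, and the basic figure of merit of the chain is its rate, the number of qubits delivered per use of a link.

This paper determines the best rate that can be kept up over arbitrary distances when the memory of the stations is not allowed to grow.

Precise definitions are given in Section~\ref{sec:def}; the following is enough to state the result. Let $\cN$ be the channel describing one link and $Q(\cN)$ its quantum capacity. No chain does better than $Q(\cN)$. To approach this value, each station can decode and re-encode a block code. If a block is lost with probability $\delta$ on one link, it survives the chain with probability about $(1-\delta)^L$. One therefore needs $\delta\ll 1/L$, which for ordinary noise forces blocks of length at least of order $\log L$. A station with a fixed memory cannot hold such a block, and any code it can decode by itself fails somewhere along a long enough chain. One might conclude that bounded memory drives the rate to zero, or at least keeps it away from $Q(\cN)$. Neither happens. Here is a short form of Theorem~\ref{th:main}.

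\begin{theo*}
For every finite-dimensional channel $\cN$ and every $R<Q(\cN)$ there is an integer $b$ with the following property. For all $L\ge1$ and $\eta>0$, a chain of $L$ links whose stations have $b$ qubits of memory transmits at rate at least $R$ with error at most $\eta$.
\end{theo*}

The proof spreads the decoding of a long block over many stations. Think of the transmitted stream as a line of registers. A station that delays the stream by one register can apply one layer of nearest-neighbour gates to it. The chain is then a noisy one-dimensional circuit, with distance playing the role of time. A fixed code on each link makes its noise small. What remains is to store information in such a circuit while giving up almost none of its width, and without any noiseless helper. This is Theorem~\ref{th:line}.

For that purpose, a block of $n$ data qubits is masked by Pauli operators controlled by a key of $O(\log n)$ qubits held in superposition. Errors on the data leave their syndrome on the key. The mask can be removed and replaced one data qubit at a time. Hence only a few keys, and the data qubits being visited, need an expensive fault-tolerant encoding. The cost is $O(\log n)$ extra qubits per block, which is small enough to be paid again at every level of a hierarchy.

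\medskip
We now turn to earlier work; see \cite{Az} for a survey. Repeaters were introduced in \cite{BDCZ}. Two qubits per station suffice if one accepts a rate that decays polynomially with the distance \cite{CTSL}. Schemes based on error correction, such as \cite{Fo,Mu}, have polylogarithmic overheads. Zwerger, Pirker, Dunjko, Briegel and D\"ur \cite{Zw} obtain a constant rate by hashing, with blocks that grow with the length of the chain. The end-to-end capacities of Pirandola \cite{Pi} concern stations of unlimited size.

On the negative side, Choe and K\"onig \cite{CK} prove that low-latency schemes need $\Omega(\log L)$ qubits per station, and give such a scheme with $O(\log^2L)$ qubits. Masajada, Philip and Streltsov \cite{MPS} prove, for broad classes of channels, that logarithmically many parallel uses of each link are needed to preserve entanglement. Niesen, Fragouli and Tuninetti \cite{NFT} had shown that classical relays which process blocks of fixed length are limited, on long chains, by the zero-error capacity. Remark~\ref{rem:log} explains why our theorem is compatible with these bounds. Harley and K\"onig \cite{HK} generate long-range entanglement with devices of constant size, arranged in a planar array.

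Fault tolerance on a line goes back to G\'acs \cite{Ga} for cellular automata and to \cite{AB,Go00} for quantum circuits. Gottesman \cite{Go14} obtained constant space overhead with non-local gates and free classical processing. Yamasaki and Koashi \cite{YK} obtained it from a tower of interleaved codes of increasing rates, a pattern that we follow. The closest work to Theorem~\ref{th:line} is that of Gidney and Bergamaschi \cite{GB}, who build a memory on a line with rate above $1/20$, under local stochastic noise and with a noiseless, non-local classical decoder. Running their circuit along a chain in the way described above would give a constant fraction of the capacity, provided that a reliable side channel carried the measurement results of all stations to the receiver. We reach the full capacity, and all error correction takes place inside the noisy stream. The sources of the individual tools are indicated in Section~\ref{sec:sim}.

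\medskip
Section~\ref{sec:def} defines the model and states the main theorems. Section~\ref{sec:sim} describes one level of the hierarchy. All proofs are collected in Section~\ref{sec:proofs}, and Section~\ref{sec:open} lists some questions.

\section{Definitions, notations and main results}\label{sec:def}

A channel is a completely positive trace-preserving map, between finite-dimensional systems unless stated otherwise. The diamond norm is written $\|\cdot\|_\diamond$, and logarithms are in base $2$.

The quantum capacity $Q(\cN)$ is the supremum of the rates at which $\cN$ simulates the identity channel with vanishing error. The error may be measured in diamond norm; this is equivalent to the other usual definitions \cite{KW}. In particular, for $R<Q(\cN)$ and $\delta>0$ there are integers $\ell,\mu$ with $\mu/\ell\ge R$, an encoder and a decoder that turn $\cN^{\otimes\ell}$ into a channel $\cN'$ on $\mu$ qubits with $\|\cN'-\id\|_\diamond\le\delta$.

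\subsection{Chains with bounded memory}

A chain has nodes $0,1,\dots,L$. Node $0$ is the sender, node $L$ is the receiver, and the others are stations. Each node $j<L$ is joined to node $j+1$ by a memoryless link $\cN$. Time is divided into slots.

\begin{defi}[code with memory $b$]\label{def:code}
In a code of length $N$ and memory $b$, every link is used once in each of $N$ consecutive slots.
\begin{itemize}
\item The sender encodes $k$ qubits into the $N$ inputs of the first link.
\item Each station owns $b$ qubits, initially in state $\ket0$. In each slot it applies a channel from its memory and the system it receives, if any, to its memory and the system it sends, if any. This channel is fixed in advance and may depend on the station and the slot.
\item The receiver decodes the $N$ outputs of the last link into $k$ qubits.
\end{itemize}
The \emph{rate} is $k/N$. The \emph{error} is $\|\Psi-\id\|_\diamond$, where $\Psi$ is the resulting channel on $k$ qubits.
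\end{defi}

Stations thus follow a timetable, but all data they keep from one slot to the next, classical or quantum, must fit in $b$ qubits. There is no side channel, shared entanglement or shared randomness. As usual for capacities, the sender and the receiver are unrestricted and noiseless.

\subsection{Capacity of a chain}

\begin{theo}\label{th:main}
Let $\cN$ be a channel and $0<R<Q(\cN)$. There are constants $b$ and $C$, depending only on $\cN$ and $R$, such that for all $L\ge1$ and $0<\eta\le1$ the chain of $L$ links has a code with memory $b$, rate at least $R$ and error at most $\eta$. Its length is at most $C\log^6(4L/\eta)$, and each station delays the stream by at most $C$ slots.
\end{theo}

The bound $Q(\cN)$ is optimal even with unlimited memory, because everything after the first link can be viewed as a decoder for that link.

Suppose next that neighbouring nodes may exchange classical messages freely, the rate still being counted per use of a quantum link. The relevant quantity is then the two-way assisted capacity $Q_\leftrightarrow(\cN)$, which is an upper bound for the same reason.

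\begin{theo}[assisted links]\label{th:assisted}
With two-way classical communication between neighbours, every rate $R<Q_\leftrightarrow(\cN)$ is achieved, for all $L$ and with any error $\eta>0$, by stations whose memory depends only on $\cN$ and $R$. The same holds for the bosonic pure-loss channel of transmissivity $\theta\in(0,1)$ and every $R<-\log(1-\theta)$.
\end{theo}

The value $-\log(1-\theta)$ is the capacity of a pure-loss chain with unlimited stations \cite{PLOB,Pi}.

For weak noise the memory can be reduced to a single qubit. Below, $A$ is the absolute constant of Theorem~\ref{th:line}.

\begin{theo}[one qubit per station]\label{th:one}
Let $0<\varepsilon\le1/2$ and $p=\varepsilon^A/5$. For all $L\ge1$ and $0<\eta\le1$ there is a code for qubit links, with memory $1$ and rate at least $1-\varepsilon$, whose error is at most $\eta$ whenever each use of each link is a channel within diamond distance $p$ of the identity. This remains true if each gate applied by a station, and each slot of storage in its memory, is replaced by a channel within diamond distance $p$ of the intended one.
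\end{theo}

\begin{rem}
One qubit is necessary. Let $\cN$ replace its input by a fixed state with probability $p>0$. With memory $0$, the slots cross the chain independently, and each of them sees a degraded erasure channel with survival probability $(1-p)^L$. The capacity vanishes once this probability is at most $1/2$ \cite{BDS}.
\end{rem}

\begin{rem}\label{rem:log}
For the same link, all $N$ uses of some link fail with probability $1-(1-p^N)^L$. Every reliable code therefore has length $N=\Omega(\log L)$, and the length in Theorem~\ref{th:main} is optimal up to the exponent. A bound on the length becomes a bound on the size of the stations if the uses of a link must take place in parallel, or within a bounded time, as in \cite{MPS,CK}. Here they take place one after another, and no station ever holds a whole codeword.
\end{rem}

\subsection{Storage on a noisy line}

Our gate set $\cG$ consists of the unitary gates $I$, $X$, $H$, CNOT, SWAP and of two irreversible gates:
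\[
\text{RESET, with Kraus operators }\ket0\bra{a};\qquad
\text{AND, with Kraus operators }\ket{a,aa'}\bra{a,a'},
\]
where $a,a'\in\{0,1\}$. Two-qubit gates are allowed in both orientations. The gates $Z$ and controlled-$Z$ are obtained from $X$ and CNOT by conjugation with $H$.

\begin{defi}[line circuit, noisy realization]
A \emph{line circuit} $\Gamma$ of width $W$ acts on wires $1,\dots,W$. Each layer partitions the wires into singletons and adjacent pairs, and applies a gate of $\cG$ to each part. An occurrence of a gate, including $I$, is a \emph{location}.

In $\Gamma^{\otimes\mu}$, each wire carries a register of $\mu$ qubits and a location with gate $g$ applies $g^{\otimes\mu}$. A \emph{$p$-noisy realization} of $\Gamma^{\otimes\mu}$ applies at each location an arbitrary channel, on the same one or two registers, within diamond distance $p$ of $g^{\otimes\mu}$.
\end{defi}

\begin{theo}\label{th:line}
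There is an absolute constant $A$ with the following property. Let $0<\varepsilon\le1/2$, $L\ge1$ and $0<\eta\le1$. There are a line circuit $\Gamma$ of depth $L$ and width $W\le C_\varepsilon\log^6(4L/\eta)$, an integer $\kappa\ge(1-\varepsilon)W$, a channel $\Enc$ from $\kappa$ to $W$ qubits and a channel $\Dec$ from $W$ to $\kappa$ qubits, such that
\[
\bigl\|\Dec^{\otimes\mu}\circ\widetilde\Gamma\circ\Enc^{\otimes\mu}-\id\bigr\|_\diamond\le\eta
\]
for every $\mu\ge1$ and every $\varepsilon^A$-noisy realization $\widetilde\Gamma$ of $\Gamma^{\otimes\mu}$.
\end{theo}

It matters that the tolerated noise does not depend on $\mu$. In Theorem~\ref{th:main}, $\mu$ is the size of a link code that is chosen after the noise level has been fixed.

\section{The simulation step}\label{sec:sim}

We explain how one line circuit simulates $n$ parallel copies of another, using little more than $n$ times its width. Nothing in this section is probabilistic.

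\subsection{Spaces of operators}

As in zero-error information theory \cite{DSW}, we describe a channel $\Phi$ by the linear span $[\Phi]$ of its Kraus operators. Products and tensor products of spaces of operators always denote linear spans. Thus $[\Phi\circ\Phi']=[\Phi][\Phi']$ and $[\Phi\otimes\Phi']=[\Phi]\otimes[\Phi']$. We write $\End$ and $\Hom$ for the spaces of all linear maps on a system and between two systems, the systems being clear from the context.

Let $F$ be a set of locations of a line circuit $\Gamma$, called \emph{faults}. The space $[\Gamma,F]$ is obtained by composing, as the circuit prescribes, the space $\End$ at each location of $F$ and the space $[g]$ at every other location with gate $g$.

A \emph{free circuit} is a sequence of gates of $\cG$ on arbitrary qubits. An \emph{error} is the insertion of $\End(\C^2)$ on one qubit at one point of the sequence. For a set $e$ of errors in a free circuit $G$, the resulting space is $[G,e]$.

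A qubit whose content is irrelevant is called \emph{scratch}, and is omitted from the notation. In the presence of scratch qubits, a space $\cA$ stands for the span of the maps $\psi\mapsto V\psi\otimes\varphi$, where $V\in\cA$ and $\varphi$ is any vector of the scratch qubits. This space is stable under all operators on the scratch qubits.

Classical control is performed by \emph{look-up}. Let $f$ be a Boolean function of a register of $r$ qubits. For each $\sigma\in f^{-1}(1)$, set a scratch flag to $1$, use $X$ and AND gates to test whether the register equals $\sigma$, and apply a CNOT from the flag to a target. This takes $O(r2^r)$ gates, and its space lies in
\begin{equation}\label{eq:lookup}
\mathrm{span}\bigl\{\ket\sigma\bra\sigma\otimes X^{f(\sigma)}:\sigma\in\F_2^r\bigr\}.
\end{equation}
The same can be done with $Z$ in place of $X$.

\subsection{Sheltered qubits}

\begin{defi}[program]
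A \emph{program} acts on qubits each of which is, at any moment, either \emph{exposed} or \emph{sheltered}. An instruction applies a gate of $\cG$ to sheltered qubits, or \emph{loads} an exposed qubit, making it sheltered, or \emph{unloads} it again. Loading and unloading act as the identity. Some qubits are sheltered throughout; all others are exposed at the start and at the end. A set of errors is \emph{admissible} if each error hits a qubit that is exposed at that moment.
\end{defi}

The next proposition says that sheltered qubits can be made immune to a given number of errors, with no space overhead for exposed qubits.

\begin{pro}\label{pro:shelter}
Let $T\ge1$ and $m=14T+1$. There are a space $\cV$ of maps from one qubit to $m^2$ qubits, containing an isometry, and a channel $\mathcal U$ with $[\mathcal U]\cV\subseteq\C I$, such that the following holds.

Every program $\Pi$ that shelters at most $d$ qubits at a time translates into a free circuit $\widehat\Pi$. This circuit has one position for each initially exposed qubit and $dm^2+m$ further positions. It has $2^{O(T)}$ gates per instruction and per permanently sheltered qubit. For each set $e$ of at most $T$ errors in $\widehat\Pi$, there is an admissible set $e'$ of at most $T$ errors in $\Pi$ such that
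\[
[\widehat\Pi,e]\,\widehat\cV\subseteq\widehat\cV\,[\Pi,e']
\qquad\text{and}\qquad
[\widehat\Pi,e]\,\Hom\subseteq\widehat\cV\,[\Pi,e']\,\Hom .
\]
Here $\widehat\cV$ is the tensor product of $\cV$ on the permanently sheltered qubits and the identity on the others.
\end{pro}

The proof uses the Bacon--Shor code \cite{Ba} and the extraction of its syndrome through gauge operators \cite{AC}. Measurement-free correction of this code appears in \cite{PBT}. Interfaces between bare and encoded qubits are studied in \cite{CM}.

\subsection{Masked blocks}

Fix $n\ge2$ and $T\ge1$, and put $r=\lceil8T\log(2n)\rceil$. Choose $2n$ vectors $\alpha_1,\beta_1,\dots,\alpha_n,\beta_n\in\F_2^r$ such that any $8T$ or fewer of them are linearly independent. This can be done greedily, since at most $(2n)^{8T-1}<2^r$ vectors are excluded at each step.

Consider $n$ data qubits and a \emph{key} of $r$ qubits. Define
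\[
\Lambda_i=\sum_{s\in\F_2^r}\ket s\bra s\otimes X_i^{\alpha_i\cdot s}Z_i^{\beta_i\cdot s},\qquad
\Lambda=\prod_{i=1}^n\Lambda_i,\qquad
J\psi=\Lambda\bigl(\ket+^{\otimes r}\otimes\psi\bigr).
\]
The $\Lambda_i$ commute, and each is a circuit of $O(r)$ gates on the key and data qubit $i$. For a Pauli operator $E=X^xZ^z$ on the data,
\begin{equation}\label{eq:syndrome}
\Lambda^\dagger E\Lambda=Z^{\sigma(E)}\otimes E,\qquad\text{where }\ \sigma(E)=\sum_i(x_i\beta_i+z_i\alpha_i).
\end{equation}
Distinct operators $X^xZ^z$ of weight at most $2T$ have distinct syndromes $\sigma(E)$. Let $E_\sigma$ be the one with syndrome $\sigma$, or $I$ if there is none. Let $\cD$ be the channel with Kraus operators
\[
D_\sigma=\bigl(\bra\sigma H^{\otimes r}\otimes E_\sigma\bigr)\Lambda^\dagger,\qquad\sigma\in\F_2^r .
\]
Write $\cP(S)$ for the space of operators on a set $S$ of data qubits, and $\cP_a$ for the sum of the $\cP(S)$ with $|S|\le a$. By \eqref{eq:syndrome},
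\begin{equation}\label{eq:decode}
[\cD]\,\cP_{2T}\,J\subseteq\C I .
\end{equation}
This is a code assisted by a few reliable qubits, of the kind considered by Fujiwara \cite{Fu}; it is also close to the coherent parity checks of \cite{Ro}. The property we need is that it can be corrected while only one data qubit at a time is unmasked.

The program $\Refresh$ uses the key, a spare key and a flag, all permanently sheltered. The spare key and the flag count as scratch before and after the program. Primes refer to the spare key.
\begin{enumerate}
\item Prepare the spare key in the state $\ket+^{\otimes r}$.
\item For $i=1,\dots,n$: load qubit $i$, apply $\Lambda_i^\dagger$, then $\Lambda_i'$, and unload it.
\item Apply $H^{\otimes r}$ to the old key.
\item For $i=1,\dots,n$: load qubit $i$ and apply $\Lambda_i'^\dagger$. By look-up on the content $\sigma$ of the old key, apply the $i$-th factor of $E_\sigma$. Apply $\Lambda_i'$ and unload qubit $i$.
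\item Swap the two keys.
\end{enumerate}
If a data qubit is already sheltered, its loading and unloading are skipped.

\begin{lem}\label{lem:refresh}
Let $e$ be an admissible set of errors in $\Refresh$, and let $S$ be the set of data qubits that it hits. Then
\[
[\Refresh,e]\subseteq\cP(S)\,J\,[\cD]\,\cP(S).
\]
\end{lem}

In particular, the output is a masked block with errors on $S$ only, whatever the input was.

\subsection{Rectangles and level reduction}

\begin{pro}\label{pro:rect}
There is an absolute constant $c$ such that for all $n\ge2$ and $t\ge1$ one can find
\begin{itemize}
\item an integer $w\le ct^3\log n$ and a space $\cE$ of maps from $n$ qubits to a \emph{block} of $n+w$ qubits,
\item an isometry $\Enc\in\cE$ and a channel $\Dec$ with $[\Dec]\,\cE\subseteq\C I$,
\item for each $g\in\cG$, acting on $\nu\in\{1,2\}$ qubits, a line circuit $\Rec(g)$ on $\nu$ adjacent blocks, called its \emph{rectangle}.
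\end{itemize}
All rectangles have the same depth, which is at least $2$, and at most $n^{ct}$ locations. For every set $F$ of at most $t$ faults in $\Rec(g)$,
\begin{align}
[\Rec(g),F]\,\cE^{\otimes\nu}&\subseteq\cE^{\otimes\nu}\,[g]^{\otimes n},\label{eq:correct}\\
[\Rec(g),F]\,\Hom&\subseteq\cE^{\otimes\nu}\,\End.\label{eq:recover}
\end{align}
\end{pro}

Given a line circuit $\Gamma$, let $\Gamma^*$ be the line circuit obtained by replacing wires by blocks and locations by rectangles. The \emph{successors} and \emph{predecessors} of a location are the next and the previous locations on its wires; there are at most two of each. The following statement is a level reduction in the sense of \cite{AB,AGP}.

\begin{pro}\label{pro:level}
Let $\Gamma$ have width $W$ and let $F$ be a set of faults in $\Gamma^*$. Call a location of $\Gamma$ \emph{heavy} if its rectangle contains more than $t$ faults. Let $F'$ consist of the heavy locations and their successors. Then
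\[
[\Dec]^{\otimes W}\,[\Gamma^*,F]\,\Enc^{\otimes W}\subseteq[\Gamma,F']^{\otimes n}.
\]
\end{pro}

\section{Proofs}\label{sec:proofs}

We first deduce the theorems from Propositions~\ref{pro:rect} and~\ref{pro:level}, and then prove the statements of Section~\ref{sec:sim}.

\subsection{Proofs for Section~\ref{sec:def} (main results)}

\begin{proof}[Proof of Theorem~\ref{th:line}]
\emph{1) The tower.}
For $k\ge1$ put
\[
t_k=21k,\qquad n_k=n(k+1)^5,\qquad V_k=n_k^{ct_k},
\]
and let $w_k$ be given by Proposition~\ref{pro:rect} for $(n_k,t_k)$. Then $\sum_kw_k/n_k=O(n^{-1}\log n)$. Since $\varepsilon\le1/2$, we can choose $2\le n\le\varepsilon^{-c_1}$, with $c_1$ absolute, so that this sum is at most $\varepsilon$. Moreover $\sum_k(\log V_k)/k!=O(\log n)$. Hence there is an absolute constant $A$ such that $p=\varepsilon^A$ satisfies
\begin{equation}\label{eq:threshold}
p\prod_{k\ge1}V_k^{1/k!}\le\frac12 .
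\end{equation}

Let $M=\log(4L/\eta)$ and let $h\ge1$ be minimal with $(h+1)!\ge M$. Then $h!\le M$. Let $\Gamma_h$ consist of one wire and $L$ identity gates. For $k=h,\dots,1$, let $\Gamma_{k-1}=\Gamma_k^*$, formed with the parameters $(n_k,t_k)$. The width of $\Gamma_0$ is $W=\prod_{k\le h}(n_k+w_k)$. With $\kappa=\prod_{k\le h}n_k$,
\[
\frac\kappa W\ge1-\sum_k\frac{w_k}{n_k}\ge1-\varepsilon,
\qquad
W\le2n^h(h+1)^5(h!)^5\le C_\varepsilon(h!)^6\le C_\varepsilon M^6 .
\]
The depth of $\Gamma_0$ is at least $L$. It suffices to prove the error bound for $\Gamma_0$: we then take for $\Gamma$ its last $L$ layers, and include the earlier ones, without noise, in the encoder.

A set $F_0$ of faults in $\Gamma_0$ determines sets $F_k=F_{k-1}'$ of faults in $\Gamma_k$. Apply Proposition~\ref{pro:level} to $\Gamma_1$, then to each of the $n_1$ copies of $\Gamma_2$, and so on. Composing the encoders and the decoders of all levels gives channels $\Enc$ and $\Dec$, independent of $F_0$, with
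\begin{equation}\label{eq:tower}
[\Dec]\,[\Gamma_0,F_0]\,[\Enc]\subseteq[\Gamma_h,F_h]^{\otimes\kappa}.
\end{equation}
The right-hand side is $\C I$ when $F_h=\emptyset$.

\smallskip
\emph{2) Bad locations.}
Put $B_0=F_0$. For $k\ge1$, let $B_k$ be the set of locations of $\Gamma_k$ whose rectangle contains at least $k+1$ elements of $B_{k-1}$. We claim that every element of $F_k$ is reached from an element of $B_k$ in at most two successor steps.

This is clear for $k=0$. Assume it for $k-1$, and let $\omega$ be a location of $\Gamma_k$ such that neither $\omega$ nor its predecessors lie in $B_k$. Rectangles have depth at least $2$. So every element of $F_{k-1}$ in the rectangle of $\omega$ is reached from an element of $B_{k-1}$ in the rectangle of $\omega$ or of a predecessor. There are at most $3k$ such elements, and each reaches at most $1+2+4=7$ locations. As $21k=t_k$, the location $\omega$ is not heavy. Heavy locations are thus at most one step from $B_k$, which proves the claim. In particular, $B_h=\emptyset$ implies $F_h=\emptyset$.

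\smallskip
\emph{3) Expansion of the noise.}
We expand over fault sets, as in the treatment of general noise in \cite{AB}. Write the channel at each location of $\Gamma_0^{\otimes\mu}$ as the ideal gate plus a map $\Delta_\omega$ with $\|\Delta_\omega\|_\diamond\le p$. Let $\Theta_F$ be the composition of $\Enc^{\otimes\mu}$, the circuit with $\Delta_\omega$ at the locations of $F$ and ideal gates elsewhere, and $\Dec^{\otimes\mu}$. The channel to be estimated is $\Psi=\sum_F\Theta_F$.

Every linear map on matrices is a linear combination of maps $\rho\mapsto K\rho K'^\dagger$. Hence $\Theta_F$ is such a combination with $K,K'$ in the $\mu$-th tensor power of the left-hand side of \eqref{eq:tower}, for $F_0=F$. If $B_h=\emptyset$, then $\Theta_F$ is therefore a scalar multiple of the identity.

Any function $f$ of the fault set has a unique expansion $f(F)=\sum_Sf_S\mathbf 1_{\{S\subseteq F\}}$. Define the norm $\|f\|=\sum_S|f_S|p^{|S|}$. It is multiplicative on functions that depend on disjoint sets of locations. The sum $\sum_{F\supseteq S}\Theta_F$ has $\Delta_\omega$ at the locations of $S$ and channels everywhere else, so its diamond norm is at most $p^{|S|}$. Consequently
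\begin{equation}\label{eq:norm}
\Bigl\|\sum_Ff(F)\Theta_F\Bigr\|_\diamond\le\|f\| .
\end{equation}

Let $\chi_1,\chi_2,\dots$ be at most $V$ indicator functions, depending on disjoint sets of locations, with $\|\chi_i\|\le q$ and $Vq\le1/2$. By inclusion--exclusion, the indicator that at least $s$ of them equal $1$ is
\[
\sum_{j\ge s}(-1)^{j-s}\binom{j-1}{s-1}\sum_{i_1<\dots<i_j}\chi_{i_1}\cdots\chi_{i_j}.
\]
Its norm is at most
\begin{equation}\label{eq:count}
\sum_{j\ge s}\binom js\frac{(Vq)^j}{j!}=\frac{(Vq)^se^{Vq}}{s!}\le\frac{2(Vq)^s}{s!}.
\end{equation}

\smallskip
\emph{4) Conclusion.}
Put $q_0=p$ and $q_k=(V_kq_{k-1})^{k+1}$. By induction and \eqref{eq:threshold},
\[
q_k^{1/(k+1)!}=(V_kq_{k-1})^{1/k!}=p\prod_{i\le k}V_i^{1/i!}\le\frac12 .
\]
In particular $V_kq_{k-1}\le1/2$. For distinct locations $\omega$ of $\Gamma_k$, the indicators of $\{\omega\in B_k\}$ depend on disjoint sets of locations of $\Gamma_0$. By \eqref{eq:count} with $s=k+1$, each has norm at most $q_k$.

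Now $Lq_h\le L2^{-M}=\eta/4$. By \eqref{eq:count} with $s=1$, the indicator of $\{B_h\ne\emptyset\}$ has norm at most $\eta/2$. By \eqref{eq:norm}, $\Psi=\lambda\,\id+\Xi$ with $\lambda\in\C$ and $\|\Xi\|_\diamond\le\eta/2$. As $\Psi$ preserves the trace, $|1-\lambda|\le\eta/2$. Thus $\|\Psi-\id\|_\diamond\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $0<\varepsilon\le1/2$ with $R/(1-\varepsilon)<Q(\cN)$. Fix a link code with $\mu/\ell\ge R/(1-\varepsilon)$ and $\|\cN'-\id\|_\diamond\le\varepsilon^A/2$. These choices do not involve $L$ or $\eta$. Take $\Gamma$, $\Enc$ and $\Dec$ from Theorem~\ref{th:line}.

The sender applies $\Enc^{\otimes\mu}$ to $\kappa\mu$ qubits and obtains $W$ registers. Each node $j<L$ applies layer $j+1$ of $\Gamma^{\otimes\mu}$ and sends the registers in order, each through its own copy of the link code. The receiver decodes the link codes and applies $\Dec^{\otimes\mu}$.

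A station works in frames of $\ell$ slots. During its frame $x$ it collects the link outputs carrying register $x$. At the end of that frame it decodes them, and applies the gate of its layer whose rightmost wire is $x$, if there is one. This gate involves at most the registers $x-1$ and $x$. Register $x-1$ is now finished; the station encodes it and sends it during the next frame. It keeps register $x$. The last register is released in the same way, one frame after its arrival. The delay is two frames, and the memory needed is
\[
b=\mu+\ell\bigl(\lceil\log d_{\rm in}\rceil+\lceil\log d_{\rm out}\rceil\bigr),
\]
where $d_{\rm in}$ and $d_{\rm out}$ are the input and output dimensions of $\cN$.

Each location is thus realized as the ideal gate followed by $\cN'$ on one or two registers. This is an $\varepsilon^A$-noisy realization, so the error is at most $\eta$. The length is $\ell W$, and the rate is $\kappa\mu/(\ell W)\ge R$.
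\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:assisted}]
Choose $\varepsilon$ as above, with $Q_\leftrightarrow$ in place of $Q$. By definition of $Q_\leftrightarrow$, some protocol with finitely many rounds and finite-dimensional registers uses the link $\ell$ times and produces $\mu\ge\ell R/(1-\varepsilon)$ Bell pairs up to $\varepsilon^A/2$ in trace norm. Teleportation turns it into a channel $\cN'$ with $\|\cN'-\id\|_\diamond\le\varepsilon^A/2$. Use this fixed protocol as the link code in the previous proof. A station needs one register, together with the workspace of one incoming and one outgoing run.

For the pure-loss channel, restrict the input to at most $P$ photons. The output then has at most $P$ photons, so we obtain a finite-dimensional channel $\cN_P$. By the hashing inequality \cite{DW}, used with backward classical communication, $Q_\leftrightarrow(\cN_P)$ is at least the entropy of any input state minus that of the resulting state of the environment. Take a thermal input of mean photon number $y$, truncated at $P$. Both states are diagonal in the photon number and have mean at most $y$. Entropy is continuous on such distributions, so as $P\to\infty$ the difference tends to $\gamma(y)-\gamma((1-\theta)y)$, where $\gamma(y)=(y+1)\log(y+1)-y\log y$. This tends to $-\log(1-\theta)$ as $y\to\infty$. Hence $R<Q_\leftrightarrow(\cN_P)$ for some $P$, and the first part applies.
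\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:one}]
Use the same scheme with $\mu=1$ and no link code. On receiving qubit $x$, a station applies the gate whose rightmost wire is $x$, if any, sends qubit $x-1$ and stores qubit $x$. Only one qubit is kept between slots. Each location of $\Gamma$ is realized by one gate, at most two slots of storage and at most two uses of a link. It is therefore within $5p=\varepsilon^A$ of the ideal gate, and Theorem~\ref{th:line} applies.
\end{proof}

\subsection{Proofs for Section~\ref{sec:sim} (simulation step)}

\begin{proof}[Proof of Proposition~\ref{pro:shelter}]
\emph{1) The grid.}
A sheltered qubit is stored in an $m\times m$ grid of qubits. Put
\[
\bar Z_i=\prod_jZ_{ij},\qquad\bar X_j=\prod_iX_{ij}.
\]
Every $\bar Z_i$ anticommutes with every $\bar X_j$. On maps $V$ from one qubit to the grid, the involutions $V\mapsto\bar Z_iVZ$ and $V\mapsto\bar X_jVX$ therefore all commute. So $\Hom$ is the direct sum, over $u,v\in\F_2^m$, of the spaces
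\[
\cV(u,v)=\bigl\{V:\ \bar Z_iV=(-1)^{u_i}VZ\ \text{ and }\ \bar X_jV=(-1)^{v_j}VX\ \text{ for all }i,j\bigr\}.
\]
Let $\cV$ be the sum of those with Hamming weights $|u|,|v|\le2T$. We use four facts, which follow from the commutation relations.
\begin{enumerate}
\item[(a)] $\cV(u,v)X=\cV(u+\mathbf1,v)$ and $\cV(u,v)Z=\cV(u,v+\mathbf1)$, where $\mathbf 1=(1,\dots,1)$.
\item[(b)] Acting on the grid, $X_{ij}$ flips $u_i$ only and $Z_{ij}$ flips $v_j$ only. In particular, the gauge operators $Z_{ij}Z_{i'j}$ preserve each $\cV(u,v)$.
\item[(c)] Let $\bar H$ apply $H$ to every qubit and transpose the grid. Then $\bar H\,\cV(u,v)=\cV(v,u)H$.
\item[(d)] CNOT gates between corresponding qubits of two grids map $\cV(u,v)\otimes\cV(u',v')$ to $\bigl(\cV(u,v+v')\otimes\cV(u+u',v')\bigr)\,\mathrm{CNOT}$.
\end{enumerate}

\smallskip
\emph{2) Correction.}
The \emph{step} for row $i$ is the following circuit. For each $i'\ne i$, reset a scratch qubit $y_{i'}$; then, for $j=1,\dots,m$, apply a pair of CNOT gates from $(i,j)$ and $(i',j)$ to $y_{i'}$. Finally, by look-up, apply $X_{i1}$ if more than $m/2$ of the $y_{i'}$ equal $1$. This uses $m$ scratch qubits.

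Without errors, on $\cV(u,v)$, the qubit $y_{i'}$ takes the value $u_i+u_{i'}$. The step thus replaces $u_i$ by the majority value of $u$, and changes nothing else.

Suppose that the step contains $a\ge1$ errors. Each pair of CNOT gates lies in the algebra generated by a gauge operator and the operators on scratch qubits. An error between the two gates of a pair can be moved past the second one, after which it acts on scratch and on at most one grid qubit. The look-up acts on the grid through $X_{i1}$ only. So the step acts on the grid by linear combinations of products of gauge operators, a power of $X_{i1}$, and at most $a$ one-qubit Pauli operators. By (b), each term changes at most $a+1\le2a$ coordinates of $u$ and at most $a$ coordinates of $v$.

A \emph{sweep} performs the steps for $i=1,\dots,m$. The circuit $\Corr$ consists of $T+1$ sweeps, $\bar H$, another $T+1$ sweeps, and $\bar H$ again. By (c), the second group of sweeps does to $v$ what the first does to $u$. An error outside the sweeps changes at most one coordinate of each vector.

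Suppose that $\Corr$ contains at most $T$ errors, and follow one term of the expansion. The vector $u$ undergoes majority updates, together with at most $2T$ other changes of a coordinate. If at some moment $u$ is within distance $5T$ of a constant vector, then it stays within distance $7T<m/2$ of that vector, because majority updates cannot then increase the distance. One of the first $T+1$ sweeps is free of errors, and it makes $u$ constant. At the end, $u$ is therefore within distance $2T$ of a constant vector, and this vector is $0$ if initially $|u|\le5T$. The same holds for $v$. By (a),
\begin{equation}\label{eq:corr}
[\Corr,e]\,\cV(u,v)\subseteq
\begin{cases}
\cV&\text{if }|u|,|v|\le5T,\\
\cV+\cV Z&\text{if }|u|\le5T,\\
\cV\,\End&\text{always.}
\end{cases}
\end{equation}
Without errors, $\Corr$ maps $\cV$ into $\cV(0,0)$.

\smallskip
\emph{3) Gates.}
A gate $g$ on $\nu$ sheltered qubits is translated into a circuit described below, followed by $\Corr$ on each of the $\nu$ grids. We show that, with at most $T$ errors, the translation maps $\cV^{\otimes\nu}$ into $\cV^{\otimes\nu}[g]$.

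For $I$, $X$ and $H$ use $I$, $\bar X_1$ and $\bar H$. For CNOT and SWAP apply the gate to all pairs of corresponding qubits. An error spreads to at most one qubit per grid. By (b), (c) and (d), all weights are at most $4T+T$ before correction, and the first case of \eqref{eq:corr} applies.

For RESET, reset every qubit of the grid. For AND, treat the rows one by one: reset two scratch qubits, add to them the parities of row $i$ in the two grids, and by look-up flip qubit $(i,1)$ of the second grid if these parities are $(0,1)$.

For $V\in\cV(u,v)$, the vector $V\ket a$ is a combination of basis states with row parities $a+u_i$. After the RESET circuit, the image of $\ket a$ is a combination of basis states with row parities $0$ in all but $T$ rows. After the AND circuit, the image of $\ket{a,a'}$ is a combination of basis states with row parities $(a,aa')$ in all but $5T$ rows. Indeed, at most $4T$ rows are wrong at the input. Each error spoils at most one more: the row it hits or, if it hits scratch, the row being treated.

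If a basis state $\varphi$ of a grid has row parities $z+u_i$, with $z\in\F_2$, then $\ket\varphi\bra z\in\sum_v\cV(u,v)$. For both gates, the map obtained before correction thus lies in
\[
\Bigl(\sum_{|u|\le5T}\sum_v\cV(u,v)\Bigr)^{\otimes\nu}[g].
\]
The second case of \eqref{eq:corr} now gives the result, because a $Z$ on an output of RESET or AND only changes the signs of the Kraus operators.

\smallskip
\emph{4) Loading and unloading.}
Vacant grids and vacant positions count as scratch.

To load a qubit, reset a vacant grid and swap the qubit into position $(1,1)$. For each $j>1$, apply $H$ to $(1,j)$ and a CNOT from $(1,j)$ to $(1,1)$. Copy the first row into all other rows with CNOT gates. This sends $\ket a$ to the uniform superposition of the arrays whose rows are all equal and have parity $a$, which is an isometry in $\cV(0,0)$. Finish with $\Corr$. Without errors the resulting map is in $\cV$. With at most $T$ errors it is in $\cV\,\End$ by \eqref{eq:corr}, which amounts to one error on the exposed qubit just before loading.

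To unload, apply $\Corr$, then CNOT gates from $(1,j)$ to $(1,1)$ for $j>1$, then from $(1,1)$ to $(i,1)$ for $i>1$. Swap $(1,1)$ back to the position of the qubit. These CNOT gates conjugate $\bar Z_1$ to $Z_{11}$ and $\bar X_1$ to $X_{11}$. They therefore turn any element of $\cV(0,0)$ into the identity tensored with a vector of the other qubits. So error-free unloading maps $\cV$ into $\C I$; discarding the scratch gives the channel $\mathcal U$. With errors, the result is some operator on the qubit, which amounts to one error just after unloading.

\smallskip
\emph{5) The translation.}
The circuit $\widehat\Pi$ applies $\Corr$ to the grid of each permanently sheltered qubit, and then the translations of the instructions in order. Call each of these pieces a gadget.

An error on a qubit that the current gadget does not use commutes with that gadget. If it hits an occupied grid, move it to the end of the last correction of that grid, or to the start of the initial correction if there has been none. If it hits scratch, it has no effect on our spaces. If it hits an exposed qubit, put it in $e'$. Also put in $e'$ one error for each loading or unloading gadget that now contains an error, as in part 4. Then $e'$ is admissible, $|e'|\le T$, and every gadget contains at most $T$ errors.

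Composing the inclusions of parts 2, 3 and 4 gives the first assertion. For the second, note that the images of the maps in the spaces $\cV(u,v)$ span the state space of a grid. By the last case of \eqref{eq:corr}, the initial corrections therefore map $\Hom$ into $\widehat\cV\,\Hom$. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refresh}]
An error on data qubit $i$ commutes with everything except the two visits to that qubit. By linearity, we may assume that the errors form three Pauli operators supported on $S$: an operator $P_0$ at the start, $P_1$ just before step 4, and $P_2$ at the end.

Since $\Lambda_i$ and $\Lambda_j'$ commute for $i\ne j$, step 2 applies $\Lambda'\Lambda^\dagger$. Let $J'$ be the encoding with the spare key. After step 3 the map applied so far is
\[
\sum_\sigma\ket\sigma\otimes J'\,\bigl(\bra\sigma H^{\otimes r}\otimes I\bigr)\Lambda^\dagger P_0,
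\]
where the first factor is the old key. By \eqref{eq:lookup}, step 4 lies in the span of the operators $\ket\sigma\bra\sigma\otimes\Lambda'E_\sigma\Lambda'^\dagger$. By \eqref{eq:syndrome}, for every data vector $\psi$,
\[
\Lambda'E_\sigma\Lambda'^\dagger\,P_1J'\psi
=\Lambda'\bigl(Z^{\sigma(P_1)}\ket+^{\otimes r}\otimes E_\sigma P_1\psi\bigr)
=\pm P_1J'E_\sigma\psi,
\]
with a sign that does not depend on $\psi$. After step 5, the factor $\ket\sigma$ is scratch. The whole program thus lies in the span of the maps $P_2P_1JD_\sigma P_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:rect}]
Put $T=4t$. We first write a program $\Pi_g$ on $\nu$ masked blocks. It has $n$ rounds, and round $j$ is as follows.
\begin{enumerate}
\item In each block, load data qubit $j$ and run $\Refresh$, keeping qubit $j$ sheltered.
\item Apply $\Lambda_j^\dagger$ in each block, apply $g$ to the $\nu$ qubits numbered $j$, and apply $\Lambda_j$ in each block.
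\item Unload the qubits numbered $j$.
\end{enumerate}
Consider a round with at most $T$ admissible errors. Errors on data qubits other than $j$ can be moved into the refresh of their block. Errors on qubit $j$ occur before loading or after unloading. By Lemma~\ref{lem:refresh}, step 1 acts on each block within $\cP(S)J[\cD]\cP_T$, where $S$ is the set of qubits other than $j$ that are hit.

Step 2 commutes with $\cP(S)$. Moreover, for any operator $K$ on the qubits numbered $j$,
\[
\Lambda_j^{\otimes\nu}K(\Lambda_j^\dagger)^{\otimes\nu}\,J^{\otimes\nu}=J^{\otimes\nu}K,
\]
since $K$ commutes with the $\Lambda_i$ for $i\ne j$. The space of the round therefore lies in
\[
(\cP_TJ)^{\otimes\nu}\,[g]_j\,([\cD]\cP_T)^{\otimes\nu},
\]
where $[g]_j$ acts on the qubits numbered $j$. By \eqref{eq:decode}, $[\cD]\cP_T\cP_TJ\subseteq\C I$. Composing the rounds, we get, for every admissible set $e'$ of at most $T$ errors,
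\begin{equation}\label{eq:program}
[\Pi_g,e']\subseteq(\cP_TJ)^{\otimes\nu}\,[g]^{\otimes n}\,([\cD]\cP_T)^{\otimes\nu}.
\end{equation}

Each block shelters at most $2r+3$ qubits at a time: two keys, a flag and two data qubits. Apply Proposition~\ref{pro:shelter}, giving each block its own grids and scratch. A block then has $n+w$ qubits, with
\[
w=(2r+3)m^2+m=O(t^3\log n).
\]
Put $\cE=\widehat\cV\,\cP_TJ$, the spare key and the flag being in arbitrary states. This space contains an isometry $\Enc$. Let $\Dec$ apply $\mathcal U$ to the grids of the key, discard everything but the key and the data, and apply $\cD$. Then $[\Dec]\cE\subseteq\C I$ by \eqref{eq:decode}. By Proposition~\ref{pro:shelter}, \eqref{eq:program} and \eqref{eq:decode}, the free circuit $\widehat\Pi_g$ satisfies the inclusions \eqref{eq:correct} and \eqref{eq:recover} in the presence of at most $T$ errors.

It remains to lay this circuit on a line. Perform its gates one at a time. Before a two-qubit gate, bring the qubits together by adjacent swaps, and undo the swaps afterwards. Fill the rest of each layer with identity gates, and add identity layers so that all rectangles have the same depth. For any gate $g'$ we have $\End=\End\,[g']\,\End$. A fault is thus covered by errors on its at most two qubits, just before and just after the gate. The routing swaps only relabel the qubits. So $t$ faults in $\Rec(g)$ amount to at most $4t=T$ errors in $\widehat\Pi_g$, and \eqref{eq:correct} and \eqref{eq:recover} follow.

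Finally, $\Pi_g$ has $O(n^2r2^r)$ instructions. Translation multiplies this by $2^{O(t)}$, and routing and filling multiply it by $O((n+w)^2)$. The number of locations is $n^{O(t)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:level}]
Let $\Gamma_{\le j}$ consist of the first $j$ layers of $\Gamma$. For a wire $x$, put $\cE_{x,j}=\Hom$ if the location of layer $j$ on that wire is heavy, and $\cE_{x,j}=\cE$ otherwise or if $j=0$. We show by induction that
\[
[\Gamma_{\le j}^*,F]\,\Enc^{\otimes W}\subseteq\Bigl(\bigotimes_x\cE_{x,j}\Bigr)[\Gamma_{\le j},F']^{\otimes n}.
\]
For $j=0$ this holds because $\Enc\in\cE$. For the inductive step, treat each location of the next layer separately.
\begin{itemize}
\item If it is heavy, it belongs to $F'$ and its output spaces are $\Hom$, so the inclusion is trivial.
\item If it is not heavy but has a heavy predecessor, it belongs to $F'$, and \eqref{eq:recover} applies.
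\item Otherwise its input spaces are $\cE$, and \eqref{eq:correct} applies.
\end{itemize}
In the first two cases we use that the space of all operators on the $n$ copies of the location is the $n$-th tensor power of the space of all operators on one copy.

Now apply $[\Dec]$ to each block. A factor $\cE$ becomes a subspace of $\C I$. A factor $\Hom$ becomes a subspace of $\End(\C^2)^{\otimes n}$. It is absorbed by the last location on that wire, which is heavy and so belongs to $F'$.
\end{proof}

\section{Open problems}\label{sec:open}

\subsection{Memory as a function of the rate}

In Theorem~\ref{th:main}, the memory is proportional to the length of a single link code whose error is polynomially small in $Q(\cN)-R$. We have not proved a lower bound. How fast must the memory grow as $R$ approaches $Q(\cN)$, for instance for the quantum erasure channel?

\subsection{Length of the code and size of the constants}

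The best length at bounded memory lies between the orders $\log L$ and $\log^6L$ for the links of Remark~\ref{rem:log}. Can the lower order be attained? We have also made no attempt to optimize $A$, and the noise level allowed by Theorem~\ref{th:one} is far from practical. It would be interesting to know the largest depolarizing noise at which one memory qubit per station supports a positive rate at all distances.

\subsection{Stations without a timetable}

The operation of a station depends on its position and on the slot, according to a fixed schedule. Does Theorem~\ref{th:main} remain true if all stations must apply the same channel in every slot?

\end{document}
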